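# Geometrically finite convergence groups on the 2-sphere are covered by Kleinian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Martin–Skora conjecture for geometrically finite convergence groups on S². In particular, such a group is topologically conjugate to a Kleinian group exactly when its parabolic subgroups are virtually abelian. We deduce the Hruska–Walsh conjecture on relatively hyperbolic groups with planar boundary. Cannon's conjecture and its relative version are special cases and are not assumed.

## 1. Introduction

Healy and Hruska [HH] give the Bowditch boundary a canonical quasisymmetric structure, and they recognize rank one lattices from the quasi-isometry type of a cusped space. We show that for boundaries in S², the topology of the action suffices.

A *convergence group* is a group G of homeomorphisms of S² in which every sequence of distinct elements has a *collapsing* subsequence gₙ. This means that gₙ → β locally uniformly off α, for some *repelling* point α and *attracting* point β. The limit set Λ is the set of attracting points, and Ω = S²∖Λ.

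A point α is *conical* if it is the repelling point of such a sequence and gₙα converges to a point other than β. A point p is *bounded parabolic* if its stabilizer G_p is infinite and acts properly and cocompactly on Λ∖{p}. We call G *geometrically finite* if |Λ| ≥ 3 and every limit point is conical or is bounded parabolic with finitely generated stabilizer. A *Kleinian group* is a discrete subgroup of Isom(ℍ³). For Kleinian groups this is the usual notion of geometric finiteness [BM].

**Theorem A.** *Let G be a geometrically finite convergence group on S². There are a geometrically finite Kleinian group Γ, an isomorphism Γ → G, and an equivariant continuous surjection φ: Ĉ → S² with the following fibres. Over a parabolic point whose stabilizer is not virtually abelian, the fibre is a closed disc. All other fibres are points.*

*In particular, G is topologically conjugate to a Kleinian group if and only if its parabolic stabilizers are virtually abelian.*

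This is the geometrically finite case of the conjecture of Martin and Skora [MS, Conjecture 6.2]. The next theorem is the conjecture of Hruska and Walsh [HW1].

**Theorem B.** *Let G be one-ended and hyperbolic relative to a family of proper subgroups. If the Bowditch boundary is planar and has no cut points, then G is virtually Kleinian.*

**Corollary C.** *If (G,ℙ) is relatively hyperbolic with Bowditch boundary S², then G modulo a finite normal subgroup is Kleinian. If the members of ℙ are virtually abelian, this quotient is a lattice, which is cocompact when ℙ is empty.*

The corollary follows from Theorem A, since the peripheral subgroups act properly and cocompactly on ℝ² and so are finitely generated. In the lattice case, the cusped Cayley graph is quasi-isometric to ℍ³ by [HH, Theorem 1.3].

### Previous results

Cannon's conjecture is the case ℙ = ∅ of Corollary C.

- It was proved when the conformal dimension is attained [BK2], for Coxeter groups [BoK], and for cubulated groups [Ma, Ha]. The first result has a relative version [R].
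- Groves, Manning and Sisto [GMS] showed that it implies the case of Corollary C with free abelian peripheral subgroups.
- Theorem B was known for boundaries containing no Sierpiński carpet, under a restriction on 2-torsion [Ha, HW2]. Special cases of Theorem A appear in [MS, HW2].

I also recall a 2026 announcement by OpenAI of a modulus proof of Cannon's conjecture. I have not been able to consult it, and I claim no priority for that case. My recollection that it passes from unbounded moduli to limit functions influenced §3. No result from it is used.

To my knowledge Theorems A and B are new even if Cannon's conjecture is granted. They allow torsion and cusps, and Theorem A makes no assumption on the topology of Λ.

### Plan

Sections 2–4 prove a uniformization theorem for metric spheres with a group action. If uniformization fails, we find a function whose level sets do not cross those of its translates. Multiplying group elements then produces more oscillation than its energy bound permits. Sections 5 and 6 deduce Theorem A, and §7 deduces Theorem B.

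We write ≲ and ≍ for inequalities up to uniform multiplicative constants, and osc(u,E) for the diameter of u(E).

## 2. A uniformization theorem

Let (Z,d) be a metric space homeomorphic to S², of diameter at most 1. Let G be a group of homeomorphisms of Z. We impose three conditions.

**(A1)** Z is doubling and linearly locally connected (LLC), and open balls are path connected.

Fix an integer Q ≥ 2 such that a ball of radius R contains ≲ (R/t)^Q points that are t-separated, for t ≤ R.

**(A2)** Each g ∈ G is assigned a point p_g ∈ Z and a radius r_g ∈ (0,1], with r₁ = 1. For each t > 0, only finitely many g have r_g ≥ t. Put p_z = z and r_z = 0 for z ∈ Z, and define

θ(a,b) = d(p_a,p_b) + r_a + r_b for a,b ∈ Z ⊔ G.

With G acting on itself by left multiplication, we require

$$\theta(g^{-1}a,g^{-1}b)\asymp\frac{r_g\,\theta(a,b)}{\theta(a,g)\,\theta(b,g)}.\tag{1}$$

A *k-ball* is an open ball of radius 2⁻ᵏ. Choose maximal 2⁻ⁿ-separated sets Vₙ. The *n-cells* are the n-balls B_v with v ∈ Vₙ. For ρ: Vₙ → [0,∞), put

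L_ρ(E) = Σ {ρ(v) : B_v meets E}.

We call ρ *admissible* for a family of continua if L_ρ ≥ 1 on every member. The modulus Modₙ of the family is the minimum of ‖ρ‖² = Σρ(v)² over admissible ρ.

For a k-ball B = B(z,t), let 𝓕(B) be the family of continua of diameter at least t in {d(z,·) ≤ 2t}. Put mₙ(B) = Modₙ𝓕(B). Given K ≥ 1, call B

- *thick* if some x ∈ G, called a *witness*, has r_x ≥ t/K and θ(z,x) ≤ Kt;
- *flat* if mₙ(B) ≤ K for all n ≥ k.

**(A3)** There is K with the following property. For every k-ball B with k ≥ 1, there are l ∈ [k,Kk] and an 𝓕(B)-admissible ρ on V_l, with ‖ρ‖² ≤ K, supported on cells that are thick or flat.

On the boundary of a hyperbolic group every ball is thick. Condition (A3) accommodates cusps and a domain of discontinuity.

**Theorem 2.1.** *Under (A1)–(A3), Z is quasisymmetric to the round sphere, and G is topologically conjugate to a Kleinian group.*

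We first record consequences of (A2). Taking a = b = 1, then b = 1, then a = b = h in (1) gives

$$r_{g^{-1}}\asymp r_g,\qquad \theta(g^{-1}a,g^{-1})\asymp\frac{r_g}{\theta(a,g)},\qquad r_{g^{-1}h}\asymp\frac{r_gr_h}{\theta(g,h)^2}.\tag{2}$$

If r_g ≍ r_h ≍ t and d(p_g,p_h) ≲ t, then g⁻¹h therefore lies in a fixed finite set. By doubling,

$$\#\{g: r_g\asymp t,\ p_g\in B(z,R)\}\lesssim (R/t)^Q\qquad(R\ge t).\tag{3}$$

If x witnesses that B = B(z,t) is thick, then θ(w,x) ≍ t + d(z,w). Hence

$$d(x^{-1}w,x^{-1}w')\asymp\frac{d(w,w')}{t+d(w,w')}\qquad(w\in10B,\ w'\in Z).\tag{4}$$

So there is d₀ > 0 such that x⁻¹ always takes members of 𝓕(B) to continua of diameter at least d₀. Let Aₙ be the modulus Modₙ of the family of all continua of diameter at least d₀.

**Lemma 2.2.** *For every k-ball B with k ≥ 1 and every n ≥ Kk, we have mₙ(B) ≲ max(1,A₀,…,Aₙ).*

*Proof.* Suppose first that B is thick, and let n ≥ k. If ρ′ realizes A_{n−k}, put ρ(v) = L_{ρ′}(x⁻¹B_v) on the n-cells meeting 3B. This is admissible. By (4) and doubling, ‖ρ‖² ≲ A_{n−k}.

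In general, take l and ρ from (A3). For v in the support of ρ, let ρ_v realize mₙ(B_v). Any member of 𝓕(B) meeting B_v contains a member of 𝓕(B_v). Thus Σρ(v)ρ_v is admissible for 𝓕(B). The supports of the ρ_v have bounded overlap, so mₙ(B) ≲ Σρ(v)²mₙ(B_v). Each B_v here is thick or flat, and the bound follows. ∎

We use the following criterion of Bonk and Kleiner [BK1, Theorem 10.4].

> A doubling LLC metric 2-sphere is quasisymmetric to the round sphere if, for some sequence of uniform graph approximations with mesh tending to zero, there are C and λ > 1 such that, for every ball B, the combinatorial 2-moduli of the chains joining B to Z∖λB have upper limit less than C.

By (A1), the incidence graphs of the n-cells are such approximations. If B is a k-ball, the union of a chain of cells from B to Z∖3B contains a member of 𝓕(B). So if ρ is 𝓕(B)-admissible, then v ↦ L_ρ(B_v) is admissible for chains, and its norm is ≲ ‖ρ‖.

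Consequently, **if (Aₙ) is bounded**, Z is quasisymmetric to the round sphere. By (1), elements of G change cross-ratios by a bounded factor. Thus G is conjugate to a uniformly quasiconformal group, and hence to a Möbius group by the theorem of Sullivan and Tukia [Su, T1]. It is discrete by (1) and the finiteness condition in (A2).

It remains to prove that (Aₙ) is bounded. For hyperbolic groups, this reduction appears in [BoK].

## 3. A function whose translates do not cross

Let u be continuous on the closure of a Jordan domain D. Call u *monotone* if every point of D is joined to ∂D by a continuum on which u is constant.

Suppose u is monotone and B = B(z,t) is a k-ball with 4B ⊂ D. Put R(B) = {t ≤ d(z,·) ≤ 2t}. Each value in u(B) is then the constant value of u on some continuum crossing R(B). This continuum belongs to 𝓕(B). If ρ on Vₙ is 𝓕(B)-admissible and n ≥ k, integration over these values gives

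$$\operatorname{osc}(u,B)\le\sum_{B_v\cap R(B)\ne\emptyset}\rho(v)\operatorname{osc}(u,B_v).\tag{5}$$

**Proposition 3.1.** *Suppose (Aₙ) is unbounded. Then there are a closed disc H ⊂ Z, with complement D, and a nonconstant continuous function u on the closure of D such that:*

*(a) u is monotone.*

*(b) Σ osc(u,B_v)² ≲ 1 uniformly in j, where the sum is over the j-cells with 4B_v ⊂ D.*

*(c) u is constant on every flat cell B_v with 4B_v ⊂ D.*

*(d) If x,y ∈ G satisfy x⁻¹H ∩ y⁻¹H = ∅, and xa, ya ∈ D, then*

*u(xa) ∈ u(xy⁻¹H) or u(ya) ∈ u(yx⁻¹H).*

*Proof.* Let n tend to infinity through indices with Aₙ = max(1,A₀,…,Aₙ). We pass to subsequences freely.

**Step 1: small energy.** Cover Z by finitely many coordinate squares (−1,1)² whose enlargements [−3,3]² have diameter less than d₀. A continuum of diameter at least d₀ crosses one of the resulting square annuli. It therefore has a subcontinuum crossing one of four rectangles, such as [1,3]×[−3,3] from left to right.

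By subadditivity, the crossing family of one fixed rectangle has modulus ≳ Aₙ. Choose coordinates (ξ₁,ξ₂) in which this is the family of left-right crossings of [0,1]².

To each crossing associate the indicator vector in ℝ^{Vₙ} of the cells it meets. Let σ have least norm in the convex hull of these vectors. Every crossing has σ-length at least ‖σ‖². So σ/‖σ‖² is admissible, and

‖σ‖² ≲ 1/Aₙ.

A bottom-top path in the square meets every left-right crossing, so its σ-length is at least 1.

Consider the nested rectangles

U = (0,1)×(−2,3), D₁ = (1/4,3/4)×(−1,2), D = (1/3,2/3)×(−1/2,3/2).

Let f₀(z) be the least σ-length of a path in U from {ξ₂ ≤ 0} to z. Then f₀ ≲ ‖σ‖ on {ξ₂ ≤ 0}, and f₀ ≥ 1 on {ξ₂ ≥ 1}. Also osc(f₀,B) ≤ L_σ(B) for every ball B ⊂ U.

Let (ψ_v) be a partition of unity subordinate to the n-cells. On the closure of D₁, let f be the truncation of 3Σf₀(v)ψ_v − 1 to [0,1]. For large n, f equals 0 on {ξ₂ ≤ 0} and 1 on {ξ₂ ≥ 1}. Moreover osc(f,B_v) ≤ 3L_σ(3B_v). Therefore

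Σ_{B_v⊂D₁} osc(f,B_v)² ≲ 1/Aₙ.

**Step 2: monotonicity.** We use Lebesgue's straightening. Let Y be the union of those components of level sets of f that meet ∂D₁. Taking Hausdorff limits shows that Y is closed.

We claim that f is constant on ∂W for each component W of D₁∖Y. Suppose a,b ∈ ∂W and f(a) < s < f(b). By unicoherence of the disc, some component C of {f = s} separates a from b. Both points are joined to ∂D₁ by level continua missing C. So C meets ∂D₁, and C ⊂ Y. But then the connected set W ∪ {a,b} misses C, a contradiction.

Put uₙ = f on Y, and uₙ = f(∂W) on each W. A connected set E either lies in one W or satisfies uₙ(E) = f(E∩Y). Thus osc(uₙ,E) ≤ osc(f,E). It follows that uₙ is continuous and

$$\sum_{v\in V_n,\ B_v\subset D_1}\operatorname{osc}(u_n,B_v)^2\lesssim 1/A_n.\tag{6}$$

By construction uₙ is monotone. It still equals 0 on {ξ₂ ≤ 0} and 1 on {ξ₂ ≥ 1}.

**Step 3: the limit.** For a j-ball B with 4B ⊂ D₁ and n ≥ Kj, inequality (5) and Lemma 2.2 give

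$$\operatorname{osc}(u_n,B)^2\lesssim A_n\sum_{v\in V_n,\ B_v\cap R(B)\neq\emptyset}\operatorname{osc}(u_n,B_v)^2.\tag{7}$$

Fix j₀ large, and let z lie in the closure of D. Sum (7) over the balls B(z,2⁻ʲ) with j₀ < j ≤ k. Each n-cell meets boundedly many of their annuli. So (6) gives

osc(uₙ,B(z,2⁻ᵏ))² ≲ 1/(k−j₀) for n ≥ Kk.

By Arzelà–Ascoli, a subsequence converges uniformly on the closure of D to a nonconstant function u. Put H = Z∖D.

Hausdorff limits of level continua give (a). Summing (7) over the j-cells gives (b). On a flat cell, (5) and (6) give osc(uₙ,B_v)² ≲ 1/Aₙ, which proves (c).

**Step 4: non-crossing.** Put g = xy⁻¹, H′ = gH and z = xa. Then H ∩ H′ = ∅ and z ∈ D ∩ gD. Let uₙ′ = uₙ∘g⁻¹. We claim that

$$\operatorname{dist}\big(u_n(z),u_n(H')\big)\cdot\operatorname{dist}\big(u_n'(z),u_n'(H)\big)\le\operatorname{Area}\big((u_n,u_n')(D\cap gD)\big).\tag{8}$$

The sets uₙ(H′) and uₙ′(H) are compact intervals. If the left side is nonzero, we may change signs so that uₙ(z) and uₙ′(z) lie above these intervals. Take any s,t with

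max uₙ(H′) < s < uₙ(z), max uₙ′(H) < t < uₙ′(z).

Extend both functions continuously from the closures of D and gD to Z. A continuum in an open subset of Z lies in one path component of that subset. Monotonicity therefore provides a loop made of four consecutive paths:

1. a path from z to H in {uₙ > s};
2. a path within H, and so in {uₙ′ < t};
3. a path from H to H′, continued within H′, in {uₙ < s};
4. a path from H′ to z in {uₙ′ > t}.

Fill this loop by a map of a square into the sphere Z. By the Poincaré–Miranda theorem, (uₙ,uₙ′) takes the value (s,t) at some point. This point is in neither H nor H′. This proves (8).

The area in (8) is at most Σ osc(uₙ,B_v) osc(uₙ′,B_v), summed over the n-cells meeting D ∩ gD. By (1), g is bi-Lipschitz. Since cells are connected, uₙ′ satisfies the bound (6) on these cells, with a constant depending on g. By Cauchy–Schwarz the area is at most C(g)/Aₙ, which tends to zero. Passing to the limit in (8) proves (d). ∎

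## 4. No such function exists

Assume that u is as in Proposition 3.1. Let k be a large integer. All implied constants in this section are independent of k.

**Step 1: many regions with stable energy.** There are ≲ 2^{Qj} cells of level j. Monotonicity therefore gives the following fact.

(∗) Suppose B = B(z,t), 4B ⊂ D and 2⁻ʲ ≤ t. Then every metric sphere about z with radius in [t,2t] meets a j-cell on which u oscillates by ≳ 2^{−Qj} osc(u,B).

Fix a ball B₀ with 10B₀ ⊂ D on which u is nonconstant. Apply (∗) to B₀ with j = 3k, using radii spaced 2^{1−k} apart. We obtain ≳ 2ᵏ cells of level 3k, each with oscillation ≳ 2^{−3Qk}, whose centres zᵢ are 2⁻ᵏ-separated.

Apply (∗) to each of these cells with j = j₁ := (6Q+3)k. Within 2^{2−3k} of each zᵢ we obtain the centres of ≳ 2^{6Qk} distinct j₁-cells with oscillation at least δ, where

δ ≍ 2^{−6Q(Q+1)k}.

All cells used below lie in 4B₀, at distance ≳ 1 from H. Give a cell B the *weight*

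w(B) = min(1, osc(u,B)/δ)².

Put Rᵢ(m) = B(zᵢ,(m+1)2^{−2k}). Let eᵢ(m) be the maximum, over 3k ≤ j ≤ (3K)ᵐj₁, of the total weight of the j-cells centred in Rᵢ(m).

Put η = 1/(20Q), and fix an integer m₀ > 12Q(Q+1)/η. By (b),

2^{6Qk} ≲ eᵢ(0) ≤ eᵢ(1) ≤ … ≤ eᵢ(m₀) ≲ δ⁻².

So each i has some m < m₀ with eᵢ(m+1) ≤ 2^{ηk}eᵢ(m). Retain ≳ 2ᵏ indices having the same m. Write eᵢ = eᵢ(m) and J = (3K)ᵐj₁, so that J ≲ k. We have shown:

**(S)** For every j ∈ [3k,3KJ], the j-cells centred in Rᵢ(m+1) have total weight at most 2^{ηk}eᵢ.

**Step 2: thick cells.** Take a family of cells realizing eᵢ, and apply (A3) to each member B. By (5), (c) and Cauchy–Schwarz, w(B) is at most K times the total weight of the thick l-cells meeting R(B).

There are O(k) possible values of l, and each l-cell arises from boundedly many B. Hence, for some lᵢ ∈ [3k,KJ], there is a family of thick lᵢ-cells with total weight ≳ eᵢ/k. Their centres are within O(2^{−3k}) of Rᵢ(m).

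**Step 3: three fixed test points.** Put b = ⌈2ηk⌉. For each cell B in this family, put δ_B = δ√w(B). Choose three values in u(B) at mutual distances at least δ_B/3, and corresponding level continua in 𝓕(B). Each continuum meets at least 2^{b−1} cells of level lᵢ+b.

Discard B if, for one of its three continua, all these smaller cells have oscillation at least δ_B/12. In that case their total weight is ≳ 2ᵇw(B). By (S) and bounded overlap, the total discarded weight is

≲ 2^{ηk−b}eᵢ = o(eᵢ/k).

For a remaining cell B, each of the three continua meets an (lᵢ+b)-cell with oscillation less than δ_B/12. Let x be a witness for B. By (4), the images of these three cells under x⁻¹ contain balls of radius ≳ 2⁻ᵇ. They therefore contain points a₁,a₂,a₃ of a fixed net with ≲ 2^{Qb} points. For these points,

$$xa_1,xa_2,xa_3\in D,\qquad |u(xa_s)-u(xa_{s'})|\ge \delta_B/6\quad(s\ne s').\tag{9}$$

Apply the pigeonhole principle to the triples, first within each region and then among the regions. An element x witnesses boundedly many lᵢ-cells. We keep the heaviest and call its weight w_x.

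We obtain an index set I and sets Sᵢ ⊂ G for i ∈ I, such that (9) holds for every x ∈ Sᵢ with **the same triple** a₁,a₂,a₃. Moreover

$$|I|\gtrsim 2^{k-3Qb},\qquad W_i:=\sum_{x\in S_i}w_x\gtrsim \frac{2^{-3Qb}e_i}{k}\gtrsim 2^{5Qk}.\tag{10}$$

Each x ∈ Sᵢ has r_x ≍ 2^{−lᵢ}, and p_x is within O(2^{−3k}) of Rᵢ(m).

**Step 4: a tournament.** Let x ∈ Sᵢ and y ∈ S_{i′}, where i ≠ i′. Call the pair *far* if

θ(x⁻¹,y⁻¹) ≥ 2^{3k} max(r_x,r_y).

By (2), x⁻¹H is within θ-distance O(r_x) of x⁻¹, and similarly for y. So a far pair has x⁻¹H ∩ y⁻¹H = ∅.

Say that x *beats* y if the pair is far and

osc(u,xy⁻¹H) ≥ δ√w_x / 6.

Apply (d) to a₁,a₂,a₃. Two of these points satisfy the same alternative. By (9), in every far pair one element beats the other.

Most pairs are far. Indeed, suppose lᵢ ≥ l_{i′}. By (3), applied to the inverses, each x ∈ Sᵢ fails to be far from only O(2^{3Qk}) elements of S_{i′}. Their weights are at most 1, whereas W_{i′} ≳ 2^{5Qk}.

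Choose x and y independently, with probabilities proportional to their weights. The pair is far with probability at least 1/2. After possibly exchanging i and i′, x beats y with probability at least 1/4. Then some y ∈ S_{i′} is beaten by elements of Sᵢ of total weight at least Wᵢ/4.

It follows that one index i has this property against at least (|I|−1)/2 indices i′. Fix this i, and fix one such y for each such i′.

**Step 5: counting products.** For each chosen y, and each x ∈ Sᵢ beating it, put g = xy⁻¹. By (2) and the definition of far,

θ(g,x) ≲ 2^{−3k}, θ(g⁻¹,y) ≲ 2^{−3k}, r_x r_y ≲ r_g ≲ 2^{−6k}.

The second estimate places p_{g⁻¹} within O(2^{−2k}) of z_{i′}. So g determines i′, hence y, hence x. Thus the products are distinct.

The same estimate shows that p_{g⁻¹} is at distance ≳ 1 from H. By (2), gH lies within O(r_g) of p_g. Choose j with 2⁻ʲ ≍ r_g. The connected set gH is covered by boundedly many j-cells, so one of them has weight ≳ w_x.

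For large k, this cell is centred in Rᵢ(m+1), and 3k ≤ j ≤ 3KJ. By (3), each cell arises from boundedly many g. Summing (S) over the O(k) possible levels gives

|I| Wᵢ ≲ k 2^{ηk} eᵢ.

By (10), this implies 2^{k−6Qb} ≲ k²2^{ηk}. But 6Qb ≤ 0.6k + O(1) and η ≤ 0.05. This is a contradiction for large k.

Hence (Aₙ) is bounded, and Theorem 2.1 is proved. ∎

## 5. Theorem A for virtually abelian parabolics

Let G be a geometrically finite convergence group on S². By [T2, Y], it has finitely many orbits of parabolic points, and it is hyperbolic relative to their stabilizers with Bowditch boundary Λ.

Let X ⊃ G be the cusped Cayley graph [GM; HH, §4]. It is proper and hyperbolic, and ∂X = Λ. Write |a| = d_X(1,a), and write (a|b) for the Gromov product at 1. We use three standard facts.

**(X1)** A sequence gₙ collapses with attracting point β and repelling point α exactly when gₙ → β and gₙ⁻¹ → α in X ∪ Λ. This holds for the action on X ∪ Λ. It also holds on S², since the two actions agree on Λ.

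**(X2)** If p is parabolic, every g ∈ G can be written as γh, where γ ∈ G_p and h lies outside a fixed neighbourhood of p in X ∪ Λ. One takes γ nearest to g in G_p.

**(X3)** Let p be one of the chosen orbit representatives, and put P = G_p. The horoball at p has vertices (γ,m) ∈ P×ℕ, and

d_X((γ,m),(γ′,m′)) = 2 log(d_P(γ,γ′) + eᵐ + e^{m′}) − m − m′ + O(1).

Up to O(1), the function b_p(a) = 2(a|p) − |a| equals the depth m inside this horoball and −d_X(a,P) outside it.

For the rest of this section, assume that the parabolic stabilizers are virtually abelian. We construct a metric satisfying (A1)–(A3).

### 5.1. The domain of discontinuity

A faithful proper action on the plane is conjugate to a Euclidean or hyperbolic isometric action [HW1, §3]. Infinite elementary hyperbolic actions become Euclidean in Fermi or horospherical coordinates. So for each representative p we can identify S²∖{p} with ℂ, in such a way that P = G_p acts by Euclidean isometries.

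If P has rank two, put U_p = ∅. If P has rank one, we may assume that it preserves ℝ. Then Λ∖{p} lies in a strip |Im z| < h₀, and we put U_p = {|Im z| > h₀} ⊂ Ω. In both cases P acts cocompactly on ℂ∖U_p. Define U_q for all parabolic q by equivariance.

**Lemma 5.1.** *For large h₀, the sets U_q have disjoint closures and are locally finite in Ω. Moreover G acts cocompactly on Ω₀ = Ω∖⋃U_q.*

*Proof.* Given distinct cosets gₙP, use (X2) to choose representatives with gₙ⁻¹ staying away from p. The closure of U_p contains no limit point other than p. By (X1), the spherical diameters of the sets gₙU_p tend to zero. Their closures, if nonempty, meet Λ. This proves local finiteness.

The lines |Im z| = h₀ are P-cocompact. Hence only finitely many P-orbits of the other sets U_q have closures meeting them. These closures are compact in ℂ, so increasing h₀ gives disjointness.

For cocompactness, assume Ω ≠ ∅ and fix z₀ ∈ Ω. Let d_S be the spherical metric. Choose compact sets E_p ⊂ ℂ whose P-translates cover ℂ∖U_p. Choose κ > 0 smaller than d_S(z₀,Λ), smaller than each d_S(p,E_p), and smaller than the spherical distance between the ends of any geodesic line through 1.

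For z ∈ Ω₀, the set

T(z) = {g : d_S(g⁻¹z₀,g⁻¹z) > κ}

is finite by (X1). If it is empty, z lies in a fixed compact neighbourhood of z₀ in Ω. Otherwise choose g ∈ T(z) with |g| maximal. We claim that the points g⁻¹z stay away from Λ.

Suppose instead that gₙ⁻¹zₙ → ξ ∈ Λ and gₙ⁻¹z₀ → ζ. Then ζ ≠ ξ. After passing to a subsequence, gₙ⁻¹ is constant or tends to ζ. So |gₙh| > |gₙ| for all large n and all h ∈ G sufficiently close to ξ.

If ξ is not parabolic, a ray from 1 to ξ contains infinitely many hᵢ ∈ G. Along a subsequence, hᵢ⁻¹ξ and hᵢ⁻¹ζ tend to the two ends of a line through 1. Fixing i large gives gₙhᵢ ∈ T(zₙ) for large n. This contradicts maximality.

If ξ = hp is parabolic, choose γₙ ∈ P with (gₙhγₙ)⁻¹zₙ ∈ E_p. Then hγₙ → ξ and (gₙhγₙ)⁻¹z₀ → p. So gₙhγₙ ∈ T(zₙ), again contradicting maximality. ∎

Thus Ω/G is a 2-orbifold that is compact outside finitely many standard ends. After increasing h₀, give Ω an invariant smooth structure and an invariant complete Riemannian metric equal to |dz|/|Im z| on each rank one region {|Im z| > h₀/2}. Let d_Ω be its distance, taken to be infinite between components. Discs of a fixed small radius are uniformly bi-Lipschitz to Euclidean discs.

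### 5.2. The metric

Define π: S² ⊔ X → X ∪ Λ as follows.

- On X and on Λ it is the identity.
- For z ∈ Ω₀, let π(z) be an element g such that g⁻¹z lies in a fixed compact subset of Ω.
- For z ∈ U_p, put π(z) = (γ,⌊log|Im z|⌋), where γ(0) is a point of P(0) nearest to Re z. Transport this definition to the other U_q.

By properness, the choices matter only up to bounded distance. So π is equivariant up to bounded error, and d_Ω(z,w) ≤ 1 implies d_X(πz,πw) = O(1).

If zₙ → ξ ∈ Λ, then πzₙ → ξ. For zₙ ∈ Ω₀ this follows from (X1). For points in a single U_q it follows from the definition. For points in distinct sets gₙU_p, normalize gₙ as in Lemma 5.1. Then both these sets and the corresponding horoballs converge to lim gₙ.

Put ℓ(a,b) = max(0, −log d_Ω(a,b)) when a,b ∈ Ω, and ℓ(a,b) = 0 otherwise. Define

⟨a,b⟩ = (πa|πb) + ℓ(a,b).

Then ⟨a,c⟩ ≥ min(⟨a,b⟩,⟨b,c⟩) − O(1). If both ℓ-terms on the right vanish, this is hyperbolicity of X. If exactly one is positive, the corresponding two projections are boundedly close. If both are positive, use the triangle inequality for d_Ω.

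For small ε > 0, the usual chain construction now gives a metric d ≍ e^{−ε⟨·,·⟩} on Z = S². We scale it to have diameter at most 1. The identity from the standard sphere to (Z,d) is continuous by the properties of π, so it is a homeomorphism.

Put r_g = e^{−ε|g|}. Let p_g be the endpoint of a ray from 1 passing uniformly close to g. Then θ ≍ e^{−ε⟨·,·⟩} on Z ⊔ G. Changing the basepoint gives

⟨g⁻¹a,g⁻¹b⟩ = ⟨a,b⟩ + |g| − ⟨a,g⟩ − ⟨b,g⟩ + O(1).

This proves (A2).

We need two local descriptions of d. For z ∈ Ω, put t_z = e^{−ε|πz|}. By definition,

$$d(z,w)\asymp t_z\,d_\Omega(z,w)^\varepsilon\ \text{ if }d_\Omega(z,w)\le1,\qquad d(z,w)\gtrsim t_z\ \text{ otherwise.}\tag{11}$$

**Lemma 5.2.** *Let p be a representative parabolic point, and let χ be the chordal metric on Z = ℂ ∪ {p}. Then*

$$d(z,w)+d(z,p)^2\asymp\chi(z,w)^\varepsilon+d(z,p)^2.\tag{12}$$

*Proof.* On (Z∖{p}) ⊔ X put

d_p(a,b) = exp(−ε(⟨a,b⟩ − ⟨a,p⟩ − ⟨b,p⟩)).

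This inversion satisfies a quasi-triangle inequality. By (X3), it is P-invariant up to a bounded factor, and

d_p((γ,m),(γ′,m′)) ≍ (|γ(0)−γ′(0)| + eᵐ + e^{m′})^ε.

For z,w ∈ U_p, write y = |Im z| + |Im w|. Then

d_p(z,w) ≍ (|z−w| + y)^ε min(1, |z−w|/y)^ε ≍ |z−w|^ε.

In rank one, cocompactness places every other point of ℂ boundedly close to a point of U_p, both for d_p and for the Euclidean metric. In rank two, each z has a γ ∈ P with d_p(z,γ) and |z−γ(0)| bounded. In both cases we obtain

1 + d_p(z,w) ≍ (1+|z−w|)^ε for all z,w ∈ ℂ.

Taking w = 0 gives d(z,p) ≍ (1+|z|)^{−ε} ≍ χ(z,p)^ε. Multiplying the last display by d(z,p)d(w,p) then gives

d(z,w) + d(z,p)d(w,p) ≍ χ(z,w)^ε + χ(z,p)^εχ(w,p)^ε.

The triangle inequality on each side yields (12). ∎

### 5.3. Verification of (A1) and (A3)

Fix a large constant R. Every ball B = B(z,t) with t ≤ 1 has one of three types.

- **(T)** It is thick, with a constant depending on R.
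- **(E)** z ∈ Ω and t ≤ t_z/R.
- **(C)** There are g ∈ G and a representative p with θ(z,g) ≲ r_g, such that z′ = g⁻¹z and t′ = t/r_g satisfy R d(z′,p)² ≤ t′ ≤ 1/R. The implied constant is independent of R.

To see this, suppose (E) fails. Then a geodesic [1,πz] has a vertex a with e^{−ε|a|} comparable to t, with constants depending on R. If a is within distance N of G, the ball is thick.

Otherwise let g be the last element of G before a on this geodesic. Then θ(z,g) ≍ r_g, and a′ = g⁻¹a has depth greater than N in a representative horoball. By (X3),

N < |a′| and N ≤ 2⟨z′,p⟩ − |a′| + O(1).

Choosing N large in terms of R gives (C).

In case (C), (1) shows that g⁻¹ multiplies distances on B(z,r_g) by ≍ 1/r_g. It sends the complement of that ball to distance ≳ 1 from z′. Put

s = (t′ + d(z′,p))² ≤ 4t′/R.

By (12),

$$d(w,w')+s\asymp\chi(w,w')^\varepsilon+s\qquad(w\in g^{-1}(10B),\ w'\in Z).\tag{13}$$

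**Condition (A1).** For large R there is c > 0 such that every ball B = B(z,t) has these two properties:

- It is covered by boundedly many balls of radius t/2.
- It contains a closed Jordan disc that contains B(z,ct).

For type (T), both follow from (4) and compactness of the sphere. For types (E) and (C), they follow from (11) and (13), using round discs.

The first property is doubling. The second implies LLC, since a closed Jordan disc and its complement are both path connected.

Replace d(z,w) by the infimum of the diameters of paths joining z to w. This bi-Lipschitz change makes open balls path connected, and it preserves the estimates above up to constants. So (A1) holds.

**Condition (A3).** Let t = 2⁻ᵏ. A ball of type (E) is flat. Indeed, put λ = (2ⁿt)^{1/ε}. By (11), there are ≲ λ² relevant n-cells, and every member of 𝓕(B) meets ≳ λ of them. A constant weight ≍ 1/λ is therefore admissible and has bounded norm.

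For types (T) and (E), take l = k and put ρ = 1 on the cells meeting 3B. These cells are respectively thick or flat, after enlarging K.

For type (C), let l be least with 2⁻ˡ ≤ r_g s. Since t² ≤ r_g s ≤ t, we have k ≤ l ≤ 2k. Consider the l-cells B_v meeting 3B for which d(g⁻¹v,p) ≥ c′t′, where c′ is a small constant independent of R.

Put λ = (t′/s)^{1/ε}. By (13) and doubling, there are ≲ λ² such cells. The image under g⁻¹ of a member of 𝓕(B) has a subcontinuum of diameter ≳ t′ at distance ≳ t′ from p. By (13), the member therefore meets ≳ λ of our cells. Again a constant weight ≍ 1/λ is admissible and has bounded norm.

It remains to show that these cells are thick or flat. Put v′ = g⁻¹v and τ = ⟨v′,p⟩. Then d(v′,p)² ≍ s, so

2⁻ˡ ≍ e^{−ε(|g|+2τ)}.

Since θ(v,g) ≲ r_g, a geodesic [1,πv] passes boundedly close to g and then follows g[1,πv′]. Fix a large constant N′.

If |πv′| < 2τ − N′, then B_v has type (E), and so is flat. Otherwise [1,πv′] contains a point a with |a| = 2τ + O(N′) and b_p(a) = O(N′). By (X3), a is boundedly close to some γ ∈ P. Then gγ witnesses that B_v is thick.

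This proves (A3). Theorem 2.1 now proves Theorem A when all parabolic stabilizers are virtually abelian. ∎

## 6. General parabolic subgroups

We open up the remaining parabolic points. Constructions of this kind are due to Dahmani, Tshishiku–Walsh and Hruska–Walsh; see [TW, HW2].

Let Π be the set of parabolic points whose stabilizers are not virtually abelian. For p ∈ Π, the finitely generated group G_p acts properly on the plane S²∖{p}. Identify this plane with the unit disc 𝔻 so that G_p acts by hyperbolic isometries. By replacing cusps with funnels, we may take the action to be convex cocompact.

Let Z_p be Ĉ with the extended action of G_p. Map Z_p to S² by collapsing Δ_p = Ĉ∖𝔻 to p. Make these choices equivariantly in p, and let φ: Ẑ → S² be the fibre product of all these maps.

Every finite fibre product is a sphere. Each bonding map collapses a disc, and so is a uniform limit of homeomorphisms. By Brown's theorem [Br], the inverse limit Ẑ is a sphere. The group G acts on it, and φ has the fibres required in Theorem A.

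**The action on Ẑ is a convergence action.** We pass to subsequences freely. A sequence of distinct elements of G_p, for p ∈ Π, collapses on Z_p with both distinguished points in Δ_p. These points have unique preimages in Ẑ. So the sequence collapses on Ẑ, as does any sequence of distinct elements in a single coset of G_p.

*Claim.* If hₙ collapses on S² with repelling point α, then a subsequence converges to a constant locally uniformly on Ẑ∖φ⁻¹(α).

Let β be the attracting point. The claim is clear if β ∉ Π. Otherwise write hₙ = γₙkₙ by (X2), with γₙ ∈ G_β and kₙ staying away from β. Then γₙ^{±1} → β. If kₙ is constant, we are in the coset case.

If not, kₙ → β′ ≠ β. By (X1), kₙ⁻¹ and kₙ⁻¹γₙ⁻¹ = hₙ⁻¹ have the same limit α. Thus kₙ eventually maps any compact subset of S²∖{α} into a fixed compact subset of S²∖{β} = 𝔻. On that set γₙ converges uniformly to a point of ∂Δ_β. This proves the claim.

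Now let gₙ collapse on S² with repelling point α. If α ∉ Π, the claim shows that it collapses on Ẑ. Otherwise write gₙ = hₙγₙ⁻¹, with γₙ ∈ G_α and hₙ⁻¹ staying away from α. The sequence γₙ⁻¹ collapses on Ẑ with attracting point over α. The sequence hₙ is constant or has repelling point different from α. The claim, applied to hₙ, again shows that gₙ collapses on Ẑ.

**The action is geometrically finite.** The closure of φ⁻¹(Λ∖Π) is invariant, so it contains the new limit set. For p ∈ Π, the set Λ∖{p} is G_p-cocompact. This closure therefore meets Δ_p only in limit points of G_p. These are conical, by convex cocompactness.

A conical point downstairs lifts to a conical point, using a subsequence of the same collapsing sequence. A parabolic point outside Π remains bounded parabolic, because φ is proper.

So §5 applies to the action on Ẑ. This completes the proof of Theorem A. ∎

Note that the virtually abelian maximal parabolic subgroups of G remain maximal parabolic in Γ.

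## 7. Proof of Theorem B

We use the following structure from [HW1, §2 and §8, proof of Theorem 8.1], which builds on the JSJ theory of Guirardel–Levitt and Haulmark–Hruska.

> Under the hypotheses of Theorem B, G is finitely generated and acts cocompactly on a bipartite JSJ tree, possibly a point. Edge groups are two-ended, and peripheral subgroups fix vertices. Vertices w of one class have two-ended stabilizers. Vertices v of the other class are rigid or quadratically hanging. Each G_v acts on S², with finite kernel, as a geometrically finite convergence group whose limit set is its pinched boundary. The stabilizers of the edges at v are distinct maximal parabolic subgroups of this action.

By Theorem A, each G_v acts on ℍ³ geometrically finitely, with finite kernel. Its incident edge groups are stabilizers of rank one cusps. We assemble these pieces, following the strategy of [Ha, HL].

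By [HL, Theorem 1.3], a finitely generated group that maps with finite kernel onto a virtual compact 3-manifold group is commensurable with that quotient. Hence G_v has a torsion-free, orientation-preserving normal subgroup G_v⁰ of finite index. If the tree is a point, we are done.

Otherwise write G_v⁰ = π₁M_v, where M_v is compact with hyperbolic interior. The G_v⁰-orbits of edges at v correspond to disjoint incompressible annuli in ∂M_v.

At each two-ended vertex w, choose equivariantly an infinite cyclic normal subgroup ⟨c_w⟩ of G_w contained in all the incident edge groups. Take n large and sufficiently divisible that c_wⁿ ∈ G_v⁰ whenever v and w are adjacent. Let K_v be the normal subgroup of G_v generated by these powers.

The Dehn filling theorem [O, Theorem 1.1] says that peripheral quotients inject in all sufficiently deep fillings. So, for large n,

K_v ∩ G_e = ⟨c_wⁿ⟩ for every edge e = (v,w).

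The group G_v⁰/K_v is the fundamental group of the compact orbifold obtained from M_v by attaching orbifold 2-handles along the annuli. Its local groups inject, so this orbifold is good. A compact good 3-orbifold has a finite manifold cover [BLP], and compact 3-manifold groups are residually finite, by [He] and geometrization. Therefore G_v/K_v is residually finite.

We can thus choose, equivariantly, finite-index normal subgroups N_v of G_v with

N_v ≤ G_v⁰ and N_v ∩ G_e = ⟨c_wⁿ⟩.

The quotients G_v/N_v, G_w/⟨c_wⁿ⟩ and G_e/⟨c_wⁿ⟩ form a finite graph of finite groups. Its fundamental group is a virtually free quotient of G. Let G′ be the preimage of a free normal subgroup of finite index. The vertex stabilizers in G′ are the groups N_v and ⟨c_wⁿ⟩, and every edge at w has stabilizer ⟨c_wⁿ⟩.

Realize each N_v by the corresponding finite cover of M_v. Realize each ⟨c_wⁿ⟩ by a solid torus, with one longitudinal boundary annulus for each incident edge. Glue along the annuli according to the quotient graph of G′. Reversing the interval factor of an annulus when necessary makes the result orientable.

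We obtain a compact 3-manifold M with nonempty boundary and π₁M = G′. It is irreducible, because its pieces are irreducible and the annuli are incompressible.

Any ℤ² in G′ is parabolic in G, so it lies in a conjugate of some N_v. It is therefore conjugate into a cusp torus of that piece, which is a boundary component of M. Thus M is Haken and atoroidal, and π₁M is not virtually abelian. Thurston's hyperbolization theorem shows that G′ is Kleinian. ∎

## References

- [BK1] M. Bonk, B. Kleiner, *Quasisymmetric parametrizations of two-dimensional metric spheres*, Invent. Math. 150 (2002).
- [BK2] M. Bonk, B. Kleiner, *Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary*, Geom. Topol. 9 (2005).
- [BLP] M. Boileau, B. Leeb, J. Porti, *Geometrization of 3-dimensional orbifolds*, Ann. of Math. 162 (2005).
- [BM] A. Beardon, B. Maskit, *Limit points of Kleinian groups and finite sided fundamental polyhedra*, Acta Math. 132 (1974).
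- [BoK] M. Bourdon, B. Kleiner, *Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups*, Groups Geom. Dyn. 7 (2013).
- [Br] M. Brown, *Some applications of an approximation theorem for inverse limits*, Proc. Amer. Math. Soc. 11 (1960).
- [GM] D. Groves, J. Manning, *Dehn filling in relatively hyperbolic groups*, Israel J. Math. 168 (2008).
- [GMS] D. Groves, J. Manning, A. Sisto, *Boundaries of Dehn fillings*, Geom. Topol. 23 (2019).
- [Ha] P. Haïssinsky, *Hyperbolic groups with planar boundaries*, Invent. Math. 201 (2015).
- [He] J. Hempel, *Residual finiteness for 3-manifolds*, Ann. of Math. Stud. 111 (1987).
- [HH] B. B. Healy, G. C. Hruska, *Cusped spaces and quasi-isometries of relatively hyperbolic groups*, arXiv:2010.09876.
- [HL] P. Haïssinsky, C. Lecuire, *Quasi-isometric rigidity of three-manifold groups*, arXiv:2005.06813.
- [HW1] G. C. Hruska, G. S. Walsh, *Planar boundaries and parabolic subgroups*, arXiv:2008.07639.
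- [HW2] G. C. Hruska, G. S. Walsh, *Relatively hyperbolic groups with planar boundaries*, arXiv:2405.20428.
- [Ma] V. Markovic, *Criterion for Cannon's conjecture*, Geom. Funct. Anal. 23 (2013).
- [MS] G. Martin, R. Skora, *Group actions on the 2-sphere*, Amer. J. Math. 111 (1989).
- [O] D. Osin, *Peripheral fillings of relatively hyperbolic groups*, Invent. Math. 167 (2007).
- [R] *On 2-sphere Bowditch boundaries attaining conformal dimension*, arXiv:2608.28346.
- [Su] D. Sullivan, *On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions*, Ann. of Math. Stud. 97 (1981).
- [T1] P. Tukia, *On two-dimensional quasiconformal groups*, Ann. Acad. Sci. Fenn. 5 (1980).
- [T2] P. Tukia, *Conical limit points and uniform convergence groups*, J. Reine Angew. Math. 501 (1998).
- [TW] B. Tshishiku, G. Walsh, *On groups with S² Bowditch boundary*, Groups Geom. Dyn. 14 (2020).
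- [Y] A. Yaman, *A topological characterisation of relatively hyperbolic groups*, J. Reine Angew. Math. 566 (2004).
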